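# On new points of abelian varieties over nilpotent extensions of odd degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any abelian variety over a number field $K$, and let $G$ be a nontrivial finite nilpotent group of odd order. We show that the $G$-extensions of $K$ that are generated by a point of $A$ have density zero when ordered by discriminant. This holds for Dirichlet density in general, and for natural density whenever the extensions satisfy an asymptotic of Malle's form. The main ingredient is a vanishing theorem for Selmer groups of twists by characters of odd prime order. It needs no hypothesis on the residual representation, and it is uniform in the representation being twisted.

## 1. Introduction

A point $P$ of a variety over a number field $K$ is *new* over an extension $L$ if $K(P)=L$. Root numbers suggest that an elliptic curve over $\mathbf Q$ has new points over half of all quadratic fields. A group of odd order has no nontrivial self-dual irreducible representation, so over Galois extensions of odd degree new points should be rare. Mazur and Rubin [MR2] began the systematic study of this question. Khawaja and Siksek [KS1, KS2] conjecture that a curve of genus at least $2$ has no new points over 100% of the fields with any given Galois group.

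Smith's method [Sm1, Sm2] applies to cyclic extensions of prime degree, under hypotheses on the torsion of the abelian variety. It treats the twists of one fixed Galois module. For a nonabelian group the module itself varies, and its conductor is typically far larger than the primes by which one can twist. In this paper we remove the hypotheses and make the method uniform in the module. Here is one consequence.

**Theorem 1.1.** *Let $A$ be an abelian variety over a number field $K$, and let $G\neq1$ be a finite nilpotent group of odd order. Among the Galois extensions of $K$ with group $G$, ordered by discriminant, those over which $A$ has a new point have Dirichlet density zero.*

### 1.1. Main results

Let $G$ be as above, let $\ell$ be the smallest prime dividing $|G|$, and let $\Omega\neq 1$ be the group of central elements of order dividing $\ell$. For a $G$-extension $L/K$ put
$$H(L)=(N\operatorname{disc}(L/K))^{\ell/((\ell-1)|G|)}.$$
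If $G$ is an $\ell$-group, we also allow $H(L)$ to be the product of the norms of the ramified primes. A set $\mathcal B$ of $G$-extensions has *Dirichlet density zero* if $\sum_{L\in\mathcal B}H(L)^{-s}=o(\sum_LH(L)^{-s})$ as $s\to1^+$.

**Theorem 1.2.** *For every abelian variety $A/K$, the set of $G$-extensions $L$ with $A(L)\neq A(L^\Omega)$ has Dirichlet density zero. It has natural density zero provided that*
$$\#\{L:H(L)\le B\}\sim cB(\log B)^b\quad\text{for some }c>0,\ b\in\mathbf R.\tag{1}$$

Theorem 1.1 follows at once. For the discriminant, (1) is predicted by Malle's conjecture. It is known for abelian $G$ [Wr], and more generally when all elements of order $\ell$ are central [KP1, Theorem 1.1].

**Corollary 1.3.** *Theorem 1.2 also holds with $A$ replaced by a smooth projective geometrically connected curve of positive genus.*

This proves the Khawaja–Siksek conjecture for Galois fields of odd degree whose group satisfies (1) and is nilpotent. It proves the Dirichlet density form for all nilpotent groups of odd order. We do not treat groups of even order.

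*Remark.* One cannot replace $L^\Omega$ by $K$. For $K=\mathbf Q$ and $G=\mathbf Z/15$, a positive proportion of the fields $L$ contain any given cyclic quintic field, and $A$ may gain points there.

To state the theorem on twists, let $\ell$ be any odd prime and $E=\mathbf Q_\ell(\zeta)$, with $\zeta$ of order $\ell$. Let $Q$ be large and put $r=(\log Q)^{1/40}$. A *twist family* consists of the following data.

* **(F1)** An irreducible $d$-dimensional representation $V$ of $G_K$ over $E$, and a set $S$ of places containing the infinite places, those above $\ell$, and those ramified in $V$. We require $\operatorname{Cl}(\mathcal O_{K,S})=1$, $|S|\le r$ and $\prod_{p\in S}Np\le Q$.
* **(F2)** A finite Galois extension $F/K$, unramified outside $S$ and containing the $\ell$-th roots of unity, such that $G_F$ acts on $V$ through a pro-$\ell$ group. Write $\mathcal G_\Sigma$ for the Galois group over $K$ of the maximal pro-$\ell$ extension of $F$ unramified outside $\Sigma$. We require $\mathcal G_S$ to have at most $r$ topological generators.
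* **(F3)** Disjoint subintervals $\mathcal I_1,\dots,\mathcal I_n$ of $[\exp((\log Q)^{0.7}),Q]$, and sets $X_j$ of primes outside $S$ with norm in $\mathcal I_j$, such that $|X_j|\ge(\sup\mathcal I_j)/(\log Q)^2$. Each $p\in X_j$ carries a character $\psi_p:G_K\to\langle\zeta\rangle$ ramified exactly at $p$. For $x\in X=\prod X_j$, put $\chi_x=\prod\psi_{x_j}$ and $V_x=V\otimes\chi_x$.
* **(F4)** For $u\in S$, subspaces $W_u\subset H^1(K_u,V_x)$ that depend only on the restriction of $\chi_x$ at $u$, with $\sum_{u\in S}(\dim W_u-\dim H^0(K_u,V_x))=0$.

Let $\operatorname{Sel}(V_x)\subset H^1(K,V_x)$ consist of the classes that are unramified outside $S$ and lie in $W_u$ for $u\in S$. Let $\nu(V)$ be the number of homothety classes of $G_K$-stable lattices in $V$. It is finite because $V$ is irreducible.

**Theorem 1.4.** *There is $c=c(\ell,d)$ such that, if $Q$ is large in terms of $K,\ell,d,n$, every twist family satisfies*
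$$\frac{\#\{x\in X:\operatorname{Sel}(V_x)\ne0\}}{|X|}\le c\,\nu(V)\,n^c\,\ell^{-n/2}.$$

### 1.2. Results from Galois cohomology

Put $\lambda=\zeta-1$. A nonzero Selmer class gives a cocycle modulo $\lambda$ that lifts modulo every $\lambda^k$. Lifting from $\lambda^k$ to $\lambda^{k+1}$ is obstructed by a pairing with dual cocycles (Section 2). In Section 3 we show that the alternating sum of this pairing over a $k$-dimensional cube of twists is a function of Frobenius elements. That function oscillates unless the two cocycles satisfy a symmetry of sign $(-1)^{k-1}$.

For a suitable lattice, only boundedly many dual cocycles satisfy this symmetry. No nontrivial one satisfies it at two consecutive levels (Lemma 2.5). These two facts replace all hypotheses on the residual representation.

### 1.3. Results from character sums

In Section 4 we deduce that the pairing is equidistributed when the symmetry fails. It follows that on average boundedly many relevant cocycles reach level $6$, and that every two further levels divide their number by $\ell$. Section 5 completes the proofs of the theorems.

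### 1.4. Prior work

Mazur and Rubin [MR2] treat simple abelian varieties whose endomorphisms are all defined over $K$. For a positive density of primes $\ell$, they find infinitely many cyclic extensions of degree $\ell^m$ in which the group of points does not grow. Fischer and Nordentoft [FN] construct abelian extensions without rank growth for modular abelian varieties. Keliher and Park [KeP] study Selmer ranks in cyclic extensions of prime degree under the extended Riemann hypothesis.

The closest work is Smith's. He bounds the moments of the rank in cyclic extensions of prime degree [Sm2, Theorem 1.1]. He also finds the distribution of $\ell^\infty$-Selmer groups in twist families, under conditions on the residual module and with constants depending on the module [Sm2, Theorem 2.14].

Several ideas below come from earlier work. Comparing Cassels–Tate pairings on cubes of twists is due to Smith [Sm1], as is adapting the lattice to the twist [Sm2, Sm3]. Our pairing is a variant of those in [Fl, MS], and Proposition 3.3 is related to higher Rédei reciprocity [KP2]. The alternating sign reflects the fact that $\zeta-1$ is skew-adjoint to first order. Li, Love and Stubley use this for the Weil pairing on superelliptic Jacobians [LLS, Lemma 3.1], and the same sign appears in derived heights [BD]. The box norm argument goes back to [BNS]. Our analytic input is the Chebotarev theorem of Lemke Oliver and Smith [LOS].

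## 2. Structure of the lifting problem

In this section we define the obstruction pairing and the class of cocycles to which it will be applied.

### 2.1. Notation and setup

Until Section 5.2 we fix a twist family with $n\ge2d+5$, and we relax the bounds in (F1) and (F2) to $O(r)$ and $Q^{O(1)}$. Implied constants depend only on $K,\ell,d,n$ and the constants in these bounds.

* $\mathcal O=\mathbf Z_\ell[\zeta]$, so that $\mathcal O/\lambda=\mathbf F_\ell$.
* $T\subset V$ is a stable lattice, $T^*=\operatorname{Hom}(T,\mathcal O(1))$, and $\bar T,\bar T^*$ are their reductions modulo $\lambda$. They are paired into $\mathbf F_\ell(1)$ by $\langle\ ,\ \rangle$.
* $T_x=T\otimes\chi_x$ and $T_x^*=T^*\otimes\chi_x^{-1}$.
* $D_u\supset I_u$ are decomposition and inertia groups at a place $u$.
* For $p\in\bigcup X_j$, we choose $\tau_p\in I_p$ with $\psi_p(\tau_p)=\zeta$ and a Frobenius element $\sigma_p\in D_p$.
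* For such $p$, the group $D_p$ acts trivially on $\mathbf F_\ell(1)$. Local duality gives an isomorphism $\iota_p:\mathbf F_\ell(1)\to\mathbf F_\ell$ with $\operatorname{inv}_p(\log_\zeta\psi_p\cup\gamma)=\iota_p(\gamma(\sigma_p))$ for unramified homomorphisms $\gamma:D_p\to\mathbf F_\ell(1)$.
* $\partial$ is the coboundary, so $(\partial m)(g)=gm-m$.

A $2$-cocycle with values in $\mathbf F_\ell(1)$ that is inflated from $D_p/I_p\cong\hat{\mathbf Z}$ has invariant zero. We use this repeatedly.

For $u\in S$, take the preimage of $W_u$ in $H^1(K_u,T_x)$, and let $W_{u,k}$ be its image in $H^1(K_u,T_x/\lambda^k)$. Define $W^*_{u,k}$ in the same way from $W_u^\perp$. The following facts are standard (see [MR1]).

* Reduction maps $W_{u,k+1}$ onto $W_{u,k}$.
* A class lies in $W_{u,k}$ if and only if its image under $\lambda^i:T_x/\lambda^k\to T_x/\lambda^{k+i}$ lies in $W_{u,k+i}$. We call this the *cartesian property*.
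* $W_{u,k}$ and $W_{u,k}^*$ are exact annihilators.

### 2.2. The $\lambda$-filtration

**Definition 2.1.** Let $Z_k(x)$ be the group of tuples $(a,m_1,\dots,m_n)$, where $a:G_K\to T_x/\lambda^k$ is a cocycle and $m_j\in T/\lambda^k$, such that:

1. $a$ vanishes on inertia groups outside $S\cup x$;
2. $a=\partial m_j$ on $I_{x_j}$;
3. the class of $a$ at each $u\in S$ lies in $W_{u,k}$.

Define $Z_k^*(x)$ in the same way using $T^*_x$.

Reduction modulo $\lambda$ maps $Z_k(x)$ to the group $\mathcal Z=Z^1(\mathcal G_S,\bar T)\times\bar T^n$. This group is independent of $x$ and has order $\ell^{O(r)}$. Call the image $\bar Z_k(x)$, and define $\bar Z_k^*(x)\subset\mathcal Z^*$ similarly. These subgroups decrease with $k$. They always contain the $\ell^d$ *trivial* elements $(\partial m,m,\dots,m)$.

On $D_{x_j}$ the cocycle $a-\partial m_j$ vanishes on inertia, so its values are fixed by inertia. Hence
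$$a-\partial m_j\ \text{ factors through }D_{x_j}/I_{x_j}\text{ and is divisible by }\lambda^{k-1}.\tag{2}$$

**Lemma 2.2.** *We have $|\bar Z_k(x)|=|\bar Z_k^*(x)|$.*

*Proof.* The classes of the cocycles $a$ form the Selmer group with conditions $W_{u,k}$ at $S$ and the unramified condition elsewhere. At a prime not dividing $\ell$, the unramified subgroup has order $|H^0|$ and its annihilator is the unramified subgroup of the dual. This is true even for ramified modules.

For $u\in S$, let $h=|H^1(K_u,T_x)[\lambda^k]|$. Then
$$|W_{u,k}|=h\,\ell^{k\dim W_u},\qquad |H^0(K_u,T_x/\lambda^k)|=h\,\ell^{k\dim H^0(K_u,V_x)}.$$
By (F4) and the Greenberg–Wiles formula [NSW, 8.7.9], the ratio $|\mathrm{Sel}|/|H^0(K,\cdot)|$ is therefore the same for $T_x/\lambda^k$ and its dual. The number of cocycles is $\ell^{kd}$ times this ratio, and each admits $\ell^{dn}$ choices of $(m_j)$. So $|Z_k|=|Z_k^*|$.

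By the cartesian property, the kernel of $Z_k\to\bar Z_k$ is $\lambda Z_{k-1}\cong Z_{k-1}$. The same holds on the dual side, and the lemma follows. ∎

### 2.3. The obstruction pairing

Let $z=(a,m)\in Z_k(x)$ and $\bar y=(\beta,m^*)\in\bar Z_2^*(x)$. By (2), $\beta=\partial m_j^*$ on $D_{x_j}$.

Working on $G_{K,S\cup x}$, lift $a$ to a cochain $\tilde a$ modulo $\lambda^{k+1}$, and put $\theta=\lambda^{-k}\partial\tilde a$. Since $\ell$ is odd, $H^3(G_{K,S\cup x},\mathbf F_\ell(1))=0$. So we may write $\theta\cup\beta=\partial\kappa$. For $u\in S$, lift $a|_{D_u}$ to a cocycle $a_u$ with class in $W_{u,k+1}$, and put $\xi_u=\lambda^{-k}(\tilde a-a_u)$. Define
$$[z,\bar y]_{k,x}=\sum_{u\in S}\operatorname{inv}_u(\xi_u\cup\beta-\kappa)+\sum_j\operatorname{inv}_{x_j}(\theta\cup m_j^*-\kappa)\in\mathbf F_\ell.\tag{3}$$

This is independent of $\kappa$ by global reciprocity. It is independent of $a_u$ because $W_{u,1}$ annihilates $\beta$. Adding $\lambda^k\eta$ to $\tilde a$ and $\eta\cup\beta$ to $\kappa$ leaves the terms at $S$ unchanged, and adds $\partial(\eta\cup m_j^*)$ at $x_j$. So (3) is well defined and bilinear.

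The same argument lets us allow ramification at further primes $p$ at which $\beta=\partial m^*$ for some $m^*$, if we add the terms $\operatorname{inv}_p(\theta\cup m^*-\kappa)$. These terms vanish for the original, unramified, choices.

**Lemma 2.3.** *For $k\ge2$, formula (3) induces a pairing $\bar Z_k(x)\times\bar Z_k^*(x)\to\mathbf F_\ell$. It vanishes when the first argument lies in $\bar Z_{k+1}(x)$ or the second lies in $\bar Z_{k+1}^*(x)$.*

*Proof.* If $z$ lifts to $Z_{k+1}(x)$, we can take $\theta,\kappa,\xi_u$ to be zero.

Now let $k\ge1$, and suppose that $\bar y$ lifts to $(b,m^*)\in Z_{k+1}^*(x)$. Then $\tilde a\cup b-\lambda^k\kappa$ is a global cocycle with values in $(\mathcal O/\lambda^{k+1})(1)$. At $u\in S$ it equals
$$a_u\cup b+\lambda^k(\xi_u\cup\beta-\kappa),$$
and $a_u\cup b$ has invariant zero. At $x_j$, use (2) to write $b=\partial m_j^*+\lambda^k\beta'$ with $\beta'$ unramified. After adding $\partial(\tilde a\cup m_j^*)$, our cocycle becomes
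$$\lambda^k(\theta\cup m_j^*-\kappa)+\lambda^k(a\cup\beta').$$
The last term has invariant zero because $a\bmod\lambda$ is unramified at $x_j$. Reciprocity gives $[z,\bar y]_{k,x}=0$.

Finally, $[\lambda z',\bar y]_{k,x}=[z',\bar y]_{k-1,x}$, which vanishes for $\bar y\in\bar Z_k^*(x)$ by what we have just shown. So the pairing depends only on $z\bmod\lambda$. ∎

### 2.4. Spanning cocycles

An element $\bar z=(\alpha,m)\in\mathcal Z$ defines an affine action $g*v=gv-\alpha(g)$ on $\bar T$. An *edge* is a tuple $\omega=(i,g,j,h)$ with $i\ne j$ in $\{1,\dots,n\}$ and $g,h\in G_K$. Its *support* is $\{i,j\}$. Put
$$\bar z(\omega)=h*m_j-g*m_i,$$
and define $\bar y(\omega)$ for $\bar y\in\mathcal Z^*$ in the same way. This is linear in $\bar z$, and it vanishes for all edges exactly when $\bar z$ is trivial.

**Definition 2.4.** We call $\bar z$ *spanning* if, for every set of $2d+2$ indices, the vectors $\bar z(\omega)$ with $\omega$ supported away from that set span $\bar T$. Let $\mathcal D_k(\bar z)$ be the group of $\bar y\in\mathcal Z^*$ such that
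$$\langle\bar z(\omega),\bar y(\omega')\rangle=(-1)^{k-1}\langle\bar z(\omega'),\bar y(\omega)\rangle\tag{4}$$
for all edges $\omega,\omega'$ with disjoint supports.

**Lemma 2.5.** *If $\bar z$ is spanning, then:*

*(a) $|\mathcal D_k(\bar z)|\le\ell^{d^2+d}$;*

*(b) every element of $\mathcal D_k(\bar z)\cap\mathcal D_{k+1}(\bar z)$ is trivial.*

*Proof.* (a) Choose edges $\omega_1,\dots,\omega_d$ for which the $\bar z(\omega_i)$ form a basis, and let $J_0$ be the union of their supports. The conditions $\bar y(\omega_i)=0$ define a subgroup of index at most $\ell^{d^2}$ in $\mathcal D_k(\bar z)$. It suffices to show that any $\bar y$ in this subgroup is trivial.

By (4), $\bar y$ vanishes on edges supported away from $J_0$. Now let $\omega'$ be any edge. Apply (4) to all $\omega$ supported away from both $J_0$ and $\omega'$. The right side is zero and the $\bar z(\omega)$ span, so $\bar y(\omega')=0$.

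(b) Since $\ell$ is odd, both sides of (4) vanish. Varying $\omega$ gives $\bar y(\omega')=0$ for every $\omega'$. ∎

Given $J\subset\{1,\dots,n\}$ and primes $x_j$ for $j\notin J$, we obtain a *restricted family* indexed by $\prod_{j\in J}X_j$. To form it, twist $V$ by $\prod_{j\notin J}\psi_{x_j}$ and add these primes to $S$. At the added primes $H^0$ and $H^1$ of $V_x$ vanish, so (F4) persists. By Section 3.1, each added prime requires at most one more generator in (F2). The stable lattices do not change.

**Lemma 2.6.** *Suppose $n\ge2d^2+4d+5$ and $\operatorname{Sel}(V_x)\ne0$. Then there are a stable lattice $T$ and a set $J$ with $|J|\ge n-2d^2-2d$ such that, in the restricted family, $\bar Z_k(x_J)$ contains a spanning element for every $k$.*

*Proof.* Let $a$ represent a nonzero Selmer class, and let $g*v=gv-a(g)$ be the affine action on $V_x$. Since $H^1(I_{x_j},V_x)=0$, there is $m_j$ with $a=\partial m_j$ on $I_{x_j}$.

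For nonempty $J$, let $T(J)$ be the $\mathcal O$-span of the differences of points of $\bigcup_{j\in J}G_K*m_j$. It is bounded and stable. It is nonzero because $a$ is not a coboundary. So it is a lattice, by irreducibility.

The element $g\tau_{x_i}g^{-1}$ acts as the homothety with ratio $\zeta$ and center $g*m_i$. It therefore moves $m_j$ by $\lambda(m_j-g*m_i)$. Hence $T(J)\supset\lambda T(\{1,\dots,n\})$ for every nonempty $J$.

Start with $J=\{1,\dots,n\}$. As long as deleting at most $2d+2$ indices makes $T(J)$ smaller, delete them. This happens at most $d$ times. Take $T=T(J)$ for the final $J$, and change $a$ by a coboundary so that one $m_j$ with $j\in J$ is zero. Then the values of $a$ and the $m_j$ for $j\in J$ lie in $T$. Their reduction modulo $\lambda$ is spanning and lifts to every level. ∎

## 3. Cup products on cubes

In this section we study how the groups $Z_k(x)$ and the pairing depend on $x$. Throughout, $5\le k\le n$.

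### 3.1. Polynomial dependence on the twist

Let $S\subset\Sigma\subset S\cup\bigcup X_j$. Fix elements $g_1,\dots,g_s\in G_K$ generating $\mathcal G_S$, with $s=O(r)$. The kernel of $\mathcal G_\Sigma\to\mathcal G_S$ is pro-$\ell$ and is normally generated by the $\tau_p$ with $p\in\Sigma\setminus S$. Passing to its Frattini quotient shows that the $g_i$ and these $\tau_p$ generate $\mathcal G_\Sigma$.

An element of $Z_k(x)$ satisfies
$$a(\tau_p)=(\chi_x(\tau_p)-1)m_j\qquad\text{for all }p\in X_j.\tag{5}$$
So it is determined by its *coordinates* $(a(g_i),m_j)$. We regard $Z_k(x)$ as a subgroup of $U=(T/\lambda^k)^{s+n}$, and likewise on the dual side.

Let $\mathcal R$ be the ring of functions $X\to\mathcal O$ of the form $\sum_J\lambda^{|J|}f_J(x_J)$, where $f_J$ depends only on the coordinates in $J$. Let $\mathcal F$ be the free profinite group on the $g_i$ and all the $\tau_p$. For $v\in U$, let $a_{v,x}:\mathcal F\to T_x/\lambda^k$ be the cocycle whose values on the generators are given by $v$ and (5).

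**Lemma 3.1.** *For $w\in\mathcal F$, the function $x\mapsto a_{v,x}(w)$ is the reduction of an element of $T\otimes\mathcal R$. In particular, it is a sum of functions of fewer than $k$ coordinates.*

*Proof.* Each $\psi_p(g)$ is $1$ modulo $\lambda$, so $x\mapsto\chi_x(g)^{\pm1}$ lies in $\mathcal R$. The claim holds for the generators. It extends to words by the cocycle relation, and to $\mathcal F$ by continuity. ∎

A *$k$-cell* is a maximal subset of $X$ on which the following data are constant:

* the restrictions $\chi_x|_{D_u}$ for $u\in S$;
* the values $\psi_{x_i}(\sigma_{x_j})$ for $i\ne j$, and the maps $\iota_{x_j}$;
* the groups $Z_i(x)$ and $Z_i^*(x)$ for $i\le k$, in coordinates.

Call a function $X\to\mathbf C$ *$k$-simple* if it is a product of functions bounded by $1$, each depending on fewer than $k$ coordinates.

**Lemma 3.2.** *There are at most $\exp(O(r^2))$ $k$-cells. The indicator function of each is a linear combination of $k$-simple functions, whose coefficients have absolute values summing to at most $\exp(O(r^3))$.*

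*Proof.* A group of order $\ell^{O(r)}$ has $\exp(O(r^2))$ subgroups and $\exp(O(r^3))$ chains of subgroups. This gives the first claim.

Suppose that a map from $X$ to an abelian group is a sum of functions of fewer than $k$ coordinates. By orthogonality of characters, the indicator of its zero set is an average of $k$-simple functions. This covers the first two kinds of data.

Now fix the restrictions $\chi_x|_{D_u}$, and take $\Sigma=S\cup\bigcup X_j$. Then $v\in Z_k(x)$ if and only if two conditions hold. First, $a_{v,x}$ vanishes on $\ker(\mathcal F\to\mathcal G_\Sigma)$. Second, for each $u\in S$, its values on fixed lifts of the elements of $D_u$ form a cocycle with class in $W_{u,k}$. These are linear conditions on the values $a_{v,x}(w)$, with coefficients independent of $x$.

By Lemma 3.1, the condition $Z_k(x)\supset U'$ is therefore a zero set of the above kind, for each subgroup $U'\subset U$. Möbius inversion on the lattice of subgroups gives the condition $Z_k(x)=U'$, with coefficient sum bounded by the number of chains. The other groups are treated in the same way. ∎

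### 3.2. The sum over a cube

Fix $\bar z=(\alpha,m)\in\mathcal Z$ and $\bar y=(\beta,m^*)\in\mathcal Z^*$ with $m_k=0$ and $m_k^*=0$. Put
$$R=\mathbf F_\ell[t_1,\dots,t_{k-1}]/(t_1^2,\dots,t_{k-1}^2),\qquad t=t_1\cdots t_{k-1}.$$

A *face* $f$ is a choice of distinct primes $p_j,q_j\in X_j$ for each $j<k$. Let $S_f$ be $S$ together with these primes. Put
$$c_j=\log_\zeta(\psi_{q_j}/\psi_{p_j}),\qquad \chi_f=\prod_{j<k}(1+c_jt_j).$$
Twist $\bar T\otimes R$ by the character $\chi_f$, and $\bar T^*\otimes R$ by $\chi_f^{-1}$. Taking the coefficient of $t$ gives an equivariant pairing of these modules into $\mathbf F_\ell(1)$.

A *solution* on $f$ is a triple $(\mathsf a,\mathsf b,\gamma)$ of the following kind. The first two entries are cocycles of $\mathcal G_{S_f}$ in these two modules, with
$$\begin{aligned}\mathsf a(g_i)&=\alpha(g_i),&\mathsf a(\tau_p)&=(\chi_f(\tau_p)-1)m_j,\\ \mathsf b(g_i)&=\beta(g_i),&\mathsf b(\tau_p)&=(\chi_f(\tau_p)^{-1}-1)m_j^*\end{aligned}\tag{6}$$
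for $p\in\{p_j,q_j\}$. The third is a $1$-cochain on $G_{K,S_f}$ with $\partial\gamma=\mathsf a\cup\mathsf b$. If they exist, $\mathsf a$ and $\mathsf b$ are unique, and their constant terms are $\alpha$ and $\beta$.

Extend $f$ by distinct $p_k,q_k\in X_k$ and by primes $x_j$ for $j>k$. For $\epsilon\in\{0,1\}^k$, let $x^\epsilon\in X$ have $j$-th coordinate $p_j$ if $\epsilon_j=0$ and $q_j$ if $\epsilon_j=1$. Write $\Delta$ for the alternating sum $\sum_\epsilon(-1)^{k-|\epsilon|}$.

**Proposition 3.3.** *Suppose that all the $x^\epsilon$ lie in one $k$-cell, on which $\bar z\in\bar Z_k$, $\bar y\in\bar Z_k^*$ and $\iota_{x_k}=\iota$. Then $f$ has a solution, and every solution satisfies*
$$\Delta[\bar z,\bar y]_{k,x^\epsilon}=\iota\big(\gamma(\sigma_{q_k})-\gamma(\sigma_{p_k})\big).$$

*Proof.* **Step 1: gluing the cocycles.** The restriction $\mathcal R'$ of $\mathcal R$ to the cube is free over $\mathcal O$ on the monomials $t_J=\prod_{j\in J}t_j$, where $t_j=\lambda\epsilon_j$ and $J\subset\{1,\dots,k\}$. The coefficient of $t_J$ in a function is $\lambda^{-|J|}$ times its iterated difference in the directions $J$ at the origin.

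For $i\ge k$, the ideal $\mathfrak a_i$ of functions with values in $\lambda^i\mathcal O$ is spanned by the $\lambda^{i-|J|}t_J$. We have $\mathcal R'/\lambda=R[t_k]/(t_k^2)$. In this ring $\mathfrak a_k$ becomes $(tt_k)$ and $\mathfrak a_{k+1}$ becomes zero. The character $\chi_{x^\epsilon}$ becomes $\chi_f(1+c_kt_k)$, where $c_k=\log_\zeta(\psi_{q_k}/\psi_{p_k})$.

Lift $\bar z$ to an element of $Z_k$ with the same coordinates at every vertex. By Lemma 3.1, the resulting cocycles form one cocycle $a$ with values in $T\otimes\mathcal R'/\mathfrak a_k$. Lift it to a cochain $\tilde a$ with values in $T\otimes\mathcal R'/\mathfrak a_{k+1}$ whose coefficient of $tt_k$ is zero. Write $\mathsf a+t_k\mathsf a'$ for the reduction of $\tilde a$ modulo $\lambda$.

Put $\theta_\epsilon=\lambda^{-k}\partial\tilde a_\epsilon$ and $\Theta=\Delta\theta_\epsilon$. Reducing $\partial\tilde a$ modulo $\lambda$ gives
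$$\partial\mathsf a=0,\qquad\partial\mathsf a'+c_k\cup\mathsf a=t\,\Theta.\tag{7}$$
Construct $\mathsf b$ from $\bar y$ in the same way. By (5), $\mathsf a$ and $\mathsf b$ factor through $\mathcal G_{S_f}$ and satisfy (6).

**Step 2: local behavior.** For $u\in S$, all the $c_j$ vanish on $D_u$. An iterated difference of the $a_\epsilon$ therefore has class in $W_{u,k}$. By the cartesian property, every coefficient of $\mathsf a$ and $\mathsf a'$ restricts to a cocycle with class in $W_{u,1}$. Likewise the coefficients of $\mathsf b$ have class in $W^*_{u,1}$.

Let $p$ be the $j$-th coordinate of some vertex. By (5), the cocycle $a-\partial m_j$ on $D_p$ factors through $D_p/I_p$ and has $I_p$-invariant values. The same is true of its reductions, and on the dual side.

It follows that $\mathsf a\cup\mathsf b$ has invariant zero at every place of $S_f$. Since $\operatorname{Cl}(\mathcal O_{K,S})=1$, it is a coboundary on $G_{K,S_f}$. So a solution exists.

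Take any solution and put $\kappa=\mathsf a'\cup\mathsf b-c_k\cup\gamma$. By (7), $\partial\kappa=\Theta\cup\beta$. Compute (3) at each vertex, allowing ramification at all primes of the cube, and apply $\Delta$. By reciprocity,
$$\Delta[\bar z,\bar y]_{k,x^\epsilon}=\sum_{u\in S}\operatorname{inv}_u(\Delta\xi_{u,\epsilon}\cup\beta-\kappa)+\sum_p\operatorname{inv}_p(\Theta\cup m_j^*-\kappa),$$
where $p$ runs over the primes of the cube and $j$ is the coordinate of $p$.

**Step 3: the local terms.** Let $u\in S$. Since $\Delta\tilde a_\epsilon=0$, we have $\lambda^k\Delta\xi_{u,\epsilon}=-\Delta a_{u,\epsilon}$. So $\Delta\xi_{u,\epsilon}$ has class in $W_{u,1}$. Also $\kappa=\mathsf a'\cup\mathsf b$ on $D_u$. Both parts of the term at $u$ vanish by orthogonality.

Now consider a prime $p$ of the cube. If $j\ne k$, then $c_k=0$ on $D_p$, by the definition of a cell. If $j=k$, then $m_j$ and $m_j^*$ vanish modulo $\lambda$. In either case the reduction of $\partial m_j$ on $D_p$ has no $t_k$-term, so $\mathsf a'$ factors through $D_p/I_p$. In either case (7) also gives, on $D_p$,
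$$\Theta\cup m_j^*-\kappa=\partial(\mathsf a'\cup m_j^*)-\mathsf a'\cup(\mathsf b-\partial m_j^*)+c_k\cup\gamma.$$
The middle term is inflated from $D_p/I_p$. So the invariant is zero when $j\ne k$.

When $j=k$, inertia acts on $\bar T\otimes R[t_k]/(t_k^2,tt_k)$ through powers of $1+t_k$. The invariance found in Step 2 forces $\mathsf a$ to be divisible by $t$ on $D_p$, and likewise $\mathsf b$. Thus $\mathsf a\cup\mathsf b=0$ on $D_p$, and $\gamma|_{D_p}$ is an unramified homomorphism. The local term is $\operatorname{inv}_p(c_k\cup\gamma)$. This is $\iota(\gamma(\sigma_{q_k}))$ at $q_k$ and $-\iota(\gamma(\sigma_{p_k}))$ at $p_k$. ∎

### 3.3. Detecting oscillation

**Lemma 3.4.** *Suppose that (4) fails for edges with supports $\{1,2\}$ and $\{3,4\}$. Let $(\mathsf a,\mathsf b,\gamma)$ be a solution on a face. Then there is $w\in G_K$, lying in the normal closure of $\tau_{q_j}$ for every $j<k$, such that $\gamma(w)\ne0$ and*
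$$\gamma(w\sigma)=\gamma(w)+\gamma(\sigma)\qquad\text{for all }\sigma\in G_K.$$

*Proof.* Write the edges as $\omega=(1,h_1,2,h_2)$ and $\omega'=(3,h_3,4,h_4)$. Put $u_j=h_j\tau_{q_j}h_j^{-1}$ for $j\le4$, and $u_j=\tau_{q_j}$ for $5\le j<k$. The element $u_j$ acts on the two modules by $1+t_j$ and $1-t_j$. For $j\le 4$, (6) gives $\mathsf a(u_j)=t_jM_j$ and $\mathsf b(u_j)=-t_jM_j^*$, where $M_j$ and $M_j^*$ have constant terms $h_j*m_j$ and $h_j*m_j^*$.

If $u,v$ act trivially on $\bar T$, then
$$\mathsf a([u,v])=(\chi_f(u)-1)\mathsf a(v)-(\chi_f(v)-1)\mathsf a(u).$$
The analogous formula holds for $\mathsf b$ with $\chi_f^{-1}$. Put
$$g=[u_{k-1},[\dots,[u_5,[u_1,u_2]]\dots]],\qquad h=[u_3,u_4],\qquad t'=t_1t_2t_5\cdots t_{k-1}.$$
Then $g$ and $h$ act trivially on both modules and on $\mathbf F_\ell(1)$, and
$$\begin{aligned}\mathsf a(g)&=t'(M_2-M_1),&\mathsf b(g)&=(-1)^{k-1}t'(M_2^*-M_1^*),\\ \mathsf a(h)&=t_3t_4(M_4-M_3),&\mathsf b(h)&=t_3t_4(M_4^*-M_3^*).\end{aligned}$$

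Take $w=[g,h]=ghg^{-1}h^{-1}$. Then $\mathsf a(w)=0$, so $\partial\gamma=\mathsf a\cup\mathsf b$ gives $\gamma(w\sigma)=\gamma(w)+\gamma(\sigma)$. In particular,
$$\gamma(w)=\gamma(gh)-\gamma(hg)=(-1)^{k-1}\langle\bar z(\omega'),\bar y(\omega)\rangle-\langle\bar z(\omega),\bar y(\omega')\rangle\ne0.\qquad∎$$

## 4. Character sums

In this section we prove that the obstruction pairing is equidistributed on cells.

Call a quantity *negligible* if it is $O(\exp(-c(\log Q)^{0.1}))$ for some constant $c>0$. Since $r^3=(\log Q)^{0.075}$, a negligible quantity stays negligible after taking a fixed root or multiplying by $\exp(O(r^3))$. Write $\mathrm e(a)=\exp(2\pi ia/\ell)$, and write $\mathbb E$ for averages.

### 4.1. The Chebotarev input

**Theorem 4.1** ([LOS, Theorem 1.9]). *Let $0<\varepsilon<1$. Call a nontrivial Galois extension $M/K$, of absolute discriminant $\Delta_M$, bad if some faithful irreducible character $\chi$ of its group satisfies*
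$$\Big|\sum_{Np\le Y}\chi(p)\Big|\ge\frac Y{\log Y}\exp\Big(-\min\Big(\frac{\sqrt\varepsilon}{18},\frac1{29[M:\mathbf Q]^{1/2}}\Big)\sqrt{\log Y}\Big)$$
*for some $Y\ge(\log\Delta_M)^{2+[M:K]/(2\varepsilon)}$. For each $D\ge2$ there is $C=C(K,D)$ such that, for $Y_0\ge3$, the number of bad $M$ with $[M:K]\le D$ and $\Delta_M\le Y_0$ is at most*
$$Y_0^{\varepsilon(1+C/\sqrt{\log\log Y_0})}(\log Y_0)^C.$$

We take $\varepsilon=(\log Q)^{-1/2}$ and consider only fields of degree $O(1)$ and discriminant $Q^{O(1)}$. Call a prime *exceptional* if it ramifies in a bad field of this kind. There are $\exp(O(\sqrt{\log Q}))$ exceptional primes, so they form a negligible proportion of each $X_j$.

Let $\tilde X_j\supset X_j$ be the set of all primes outside $S$ with norm in $\mathcal I_j$. If such a field is not bad, then by (F3) each of its faithful irreducible characters has negligible average over $\tilde X_j$.

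### 4.2. Equidistribution of the obstruction

**Proposition 4.2.** *The data $(D_p,\tau_p,\sigma_p)$ can be chosen so that the following holds. Let $5\le k\le n$, let $\mathcal C$ be a $k$-cell, and let $\bar z\in\bar Z_k$ and $\bar y\in\bar Z_k^*\setminus\mathcal D_k(\bar z)$ on $\mathcal C$. Then*
$$\frac1{|X|}\sum_{x\in\mathcal C}\mathrm e([\bar z,\bar y]_{k,x})$$
*is negligible.*

*Proof.* For a function $\Phi$ on a product of $k$ finite sets, the box norm $\|\Phi\|$ is defined as follows: $\|\Phi\|^{2^k}$ is the average over all cubes of the product of the values of $\Phi$ at the vertices, conjugated at alternate vertices. Applying Cauchy–Schwarz $k$ times gives
$$|\mathbb E\,\Phi\phi_1\cdots\phi_k|\le\|\Phi\|\tag{8}$$
whenever $|\phi_j|\le1$ and $\phi_j$ is independent of the $j$-th coordinate.

Let $\bar y\notin\mathcal D_k(\bar z)$. After relabeling the indices, we may assume that (4) fails as in Lemma 3.4. After subtracting trivial elements, we may assume $m_k=0$ and $m_k^*=0$. This changes neither (4) nor the pairing.

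**Step 1: choosing the data.** Choose a solution on each face that has one, and a Frobenius element $\sigma_q$ for every $q\in\tilde X_k$. Fix an isomorphism $\iota:\mathbf F_\ell(1)\to\mathbf F_\ell$. For $p\in\prod_{j<k}X_j$, define a function on $\prod_{j<k}X_j\times\tilde X_k$ by
$$\Psi_p(q,q_k)=\mathrm e\big(\iota\gamma_{p,q}(\sigma_{q_k})\big)$$
if $(p,q)$ is a face with a solution, and by $0$ otherwise.

Conjugate the data at the primes by independent Haar-random elements of $G_K$. The solutions can be chosen to depend only on the data at $X_1,\dots,X_{k-1}$. We claim that $\mathbb E_p\|\Psi_p\|^{2^k}$ has negligible expectation.

This quantity is an average, over $p,q^0,q^1\in\prod_{j<k}X_j$, of terms that are either zero or equal to
$$\big|\mathbb E_{q_k\in\tilde X_k}\varphi(\sigma_{q_k})\big|^2,\qquad\varphi=\mathrm e\Big(\iota\sum_{\epsilon\in\{0,1\}^{k-1}}(-1)^{|\epsilon|}\gamma_{p,q^\epsilon}\Big).\tag{9}$$
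Here $q^\epsilon=(q_j^{\epsilon_j})_j$. Discarding a negligible proportion of terms, we may assume that the $3(k-1)$ primes are distinct and not exceptional.

For a solution, consider the elements that act trivially on the modules and on $\mathbf F_\ell(1)$, and on which $\mathsf a,\mathsf b,\gamma$ vanish. They form a subgroup of bounded index, under which $\gamma$ is left invariant. So $\varphi$ factors through a Galois group of bounded order, whose field is unramified outside $S$ and these $3(k-1)$ primes. That field has discriminant $Q^{O(1)}$.

Take $w$ from Lemma 3.4 for the face $(p,q^0)$. Every other face in (9) omits some $q_j^0$, so $w$ is trivial in the corresponding group $G_{K,S_f}$. Hence $\varphi(w\sigma)=\varsigma\,\varphi(\sigma)$ for a constant $\varsigma\ne1$.

The average $\varphi^\natural$ of $\varphi$ under conjugation is therefore a bounded combination of irreducible characters whose kernels do not contain $w$. The field cut out by such a character is ramified at $q_1^0$, so it is not bad. Thus $\varphi^\natural$ has negligible average over $\tilde X_k$. By independence, the expectation of (9) over the elements $\sigma_{q_k}$ is at most
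$$|\mathbb E_{q_k}\varphi^\natural(\sigma_{q_k})|^2+1/|\tilde X_k|.$$
This proves the claim.

There are only $\ell^{O(r)}$ possibilities for $k,\bar z,\bar y,\iota$ and the relabeling. So some choice of the data makes $\mathbb E_p\|\Psi_p\|$ negligible for all of them.

**Step 2: the sum over a cell.** Let $\iota$ be the value of $\iota_{x_k}$ on $\mathcal C$. Fix $x_j$ for $j>k$, and put $\Phi(x)=1_{\mathcal C}(x)\,\mathrm e([\bar z,\bar y]_{k,x})$. By (8), it suffices to show that $\|\Phi\|$ is negligible.

Cubes with some $p_j=q_j$ form a negligible proportion. By Proposition 3.3, any other cube contributes
$$\Psi_p(q,q_k)\,\overline{\Psi_p(q,p_k)}\,\prod_\epsilon1_{\mathcal C}(x^\epsilon).$$
Fix $p_1,\dots,p_k$ and average over $q_1,\dots,q_k$. Apart from the first factor and the indicator at $\epsilon=(1,\dots,1)$, every factor is independent of some $q_j$. Expand that indicator by Lemma 3.2. Extend the range of $q_k$ to $\tilde X_k$ by inserting $1_{X_k}(q_k)$, which costs a factor $O((\log Q)^2)$. Then (8) bounds the average by $\exp(O(r^3))\|\Psi_p\|$, and Step 1 finishes the proof. ∎

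## 5. Consequences of the lifting estimates

In this section we prove the results stated in Section 1.1.

### 5.1. Counting spanning cocycles

**Proposition 5.1.** *The proportion of $x\in X$ for which $\bar Z_{n+1}(x)$ contains a spanning element is at most $\ell^{d^2+d-\lfloor(n-5)/2\rfloor}$, up to a negligible error.*

*Proof.* Conjugating $D_{x_j}$ moves $m_j$ within its orbit, so the property in question does not depend on the data $(D_p,\tau_p,\sigma_p)$. Choose them as in Proposition 4.2. All inequalities below hold up to negligible errors. These may be summed over all cells and all $\bar z$, by Lemma 3.2.

Let $5\le k\le n$, and let $\mathcal C$ be a $k$-cell on which $\bar z\in\bar Z_k$. By Lemma 2.3, the indicator of $\bar z\in\bar Z_{k+1}(x)$ is at most the average of $\mathrm e([\bar z,\bar y]_{k,x})$ over $\bar y\in\bar Z_k^*$. Proposition 4.2 gives
$$\Pr\big(x\in\mathcal C,\ \bar z\in\bar Z_{k+1}(x)\big)\le\pi_k\Pr(x\in\mathcal C),\qquad\pi_k=\frac{|\mathcal D_k(\bar z)\cap\bar Z_k^*|}{|\bar Z_k^*|}.\tag{10}$$

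Let $N_k$ be the average number of spanning elements of $\bar Z_k(x)$. Take $k=5$ in (10) and use Lemmas 2.5(a) and 2.2. This gives
$$N_6\le\mathbb E\,\frac{\ell^{d^2+d}|\bar Z_5|}{|\bar Z_5^*|}=\ell^{d^2+d}.$$

Now let $5\le k<n$, and let $\bar z\in\bar Z_k(x)$ be spanning. If $\pi_k<1$, then $\pi_k\le1/\ell$, and we apply (10) at level $k$.

Suppose instead that $\pi_k=1$ and $\bar z\in\bar Z_{k+1}(x)$. Since $\bar z$ is nontrivial, Lemma 2.2 shows that $\bar Z_{k+1}^*(x)$ contains a nontrivial element. This element lies in $\mathcal D_k(\bar z)$, so by Lemma 2.5(b) it does not lie in $\mathcal D_{k+1}(\bar z)$. Hence $\pi_{k+1}\le1/\ell$. The $(k+1)$-cells refine the $k$-cells, so we can apply (10) at level $k+1$ to these $x$.

The two cases together give $N_{k+2}\le N_k/\ell$, and the proposition follows. ∎

### 5.2. Proof of Theorem 1.4

By enlarging $c$, we may assume $n\ge2d^2+4d+5$. Apply Lemma 2.6. There are $\nu(V)$ choices for $T$ up to scaling, and at most $(n+1)^{2d^2+2d}$ choices for $J$. For each of these, fix the coordinates outside $J$ and apply Proposition 5.1 to the restricted family. Summing the bounds proves the theorem. ∎

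### 5.3. Central ramification

We return to the setting of Theorem 1.2. It is equivalent to count surjections $\phi:G_K\to G$, since each field arises from $|\operatorname{Aut}G|$ of them.

Let $B\to\infty$. For natural density, put $w(h)=1_{h\le B}$ and assume (1). For Dirichlet density, put $w(h)=h^{-1-1/\log B}$. Let $\mathcal N=\sum_\phi w(H(\phi))$. In the second case $\mathcal N\gg1$, because $G$-extensions exist by Shafarevich's theorem. In both cases $w$ is nonincreasing, and
$$\sum_\phi w(yH(\phi))\sim\mathcal N/y\quad\text{uniformly for }|\log y|\le(\log B)^{0.95},\tag{11}$$
$$w(h)\le\mathcal N(\log B)^{O(1)}h^{-1-1/\log B}.\tag{12}$$
We say that *almost all* $\phi$ have a property if the others have total weight $o(\mathcal N)$. Define $Q$ by $\log Q=(\log B)^{1.01}$.

Let $\omega(\phi)$ be the number of ramified primes. Let $L'$ be the subfield of $L$ fixed by the Sylow $\ell$-subgroup, and let $R(\phi)$ be the product of the norms of the primes ramified in $L'$. Call $\phi$ *typical* if $H(\phi)\le\sqrt Q$ and both $\omega(\phi)$ and $\log R(\phi)$ are at most $(\log Q)^{1/50}$.

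**Lemma 5.2.** *Almost all $\phi$ are typical.*

*Proof.* Induction along a central series shows that $O(1)^{\omega+1}$ homomorphisms are ramified at a given set of $\omega$ primes. A ramified prime contributes at least $Np$ to $H$. It contributes at least $Np^{1+\ell^{-2}}$ if it ramifies in $L'$, because its ramification index then exceeds $\ell$. Comparing with an Euler product gives
$$\sum_\phi2^{\omega(\phi)}R(\phi)^{\ell^{-2}}H(\phi)^{-1-1/(2\log B)}\le(\log B)^{O(1)}.\tag{13}$$
By (12) and (13), the atypical $\phi$ have weight at most $\mathcal N(\log B)^{O(1)}\exp(-c(\log B)^{0.01})$. ∎

Fix a subgroup $C\subset\Omega$ of order $\ell$ and identify it with $\langle\zeta\rangle$. Adjoin to $K$ all $\ell$-th roots of all elements whose divisor is divisible by $\ell$. Let $\mathcal P$ be the set of primes not dividing $\ell$ that split completely in this finite extension. By class field theory, each $p\in\mathcal P$ carries a character $\psi_p:G_K\to C$ ramified exactly at $p$.

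Fix $n\ge2$. For $0\le j\le n$ put $a_j=\lceil(\log Q)^{0.7+0.2j/n}\rceil$. For $j\geq1$ let
$$\mathcal P_j=\{p\in\mathcal P:a_{j-1}<\log Np\le a_j\},\qquad\Lambda_j=(\ell-1)\sum_{p\in\mathcal P_j}\frac1{Np}.$$
Then $\Lambda_j\to\infty$. Let $\omega_j(\phi)$ count the $p\in\mathcal P_j$ with $\phi(I_p)=C$.

For such a prime we can write uniquely $\phi=\phi_0\psi_p^e$, with $e\in\mathbf F_\ell^\times$ and $\phi_0$ unramified at $p$. If some other prime also has inertia group $C$, then $\phi_0$ is surjective. Conversely, if $\phi_0$ is surjective and unramified at $p$, then $\phi_0\psi_p^e$ is surjective and $H(\phi_0\psi_p^e)=H(\phi_0)Np$.

**Lemma 5.3.** *Almost all $\phi$ satisfy $\omega_j(\phi)\ge(1-1/n)\Lambda_j$ for every $j$.*

*Proof.* By the correspondence just described and (11),
$$\sum_\phi w(H(\phi))\,\omega_j\sim\Lambda_j\mathcal N,\qquad\sum_\phi w(H(\phi))\,\omega_j(\omega_j-1)\le(1+o(1))\Lambda_j^2\mathcal N.$$
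Here the terms for which removing the primes destroys surjectivity contribute $O(\mathcal N)$. The pairs $(\phi_0,p)$ with $\phi_0$ ramified at $p$ contribute $o(\mathcal N)$, by (12) and (13). Chebyshev's inequality gives the lemma. ∎

### 5.4. Proofs of Theorem 1.2 and Corollary 1.3

Let $\mathcal B$ be the set of $\phi$ with $\operatorname{rank}A(L)>\operatorname{rank}A(L^C)$. We first show that almost no $\phi$ lies in $\mathcal B$.

**Twists of one extension.** Fix a typical $\phi_0$, with field $L_0$. Let $\rho$ be the representation of $G$ over $E$ induced from $C=\langle\zeta\rangle$. If $\chi:G_K\to C$ and $\phi_0\chi\in\mathcal B$, then $(A(L)\otimes\rho)^G\ne0$. By the Kummer map, the Bloch–Kato Selmer group [BK] of $V_\ell A\otimes\rho\phi_0\otimes\chi$ is nonzero.

The representation $V_\ell A\otimes\rho\phi_0$ is a summand of $V_\ell A'\otimes E$, where $A'=\operatorname{Res}_{L_0/K}A$. By [Fa], it is a sum of irreducible representations $V$, each cut out by an idempotent of $\operatorname{End}(A')\otimes E$. So some $V\otimes\chi$ has nonzero Selmer group.

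We check the hypotheses of Theorem 1.4 for each such $V$.

* Let $S$ consist of the primes ramified in $L_0$, together with a fixed set containing the infinite places, the primes above $\ell$, the bad primes of $A$, and generators of the class group. Then (F1) holds for large $Q$.
* Let $F=L_0'\,K(A[\ell],\mu_\ell)$. This field has bounded degree, so its class number $h_F$ satisfies $\log h_F\ll1+\log R(\phi_0)$. By class field theory, $\mathcal G_S$ has $O(|S|+\log h_F)$ generators. This gives (F2).
* Let $W_u=H^1_f(K_u,V\otimes\chi)$. The sum in (F4) is then the difference of the dimensions that the idempotent cuts out of the two modules
$$\operatorname{Lie}A'\qquad\text{and}\qquad\bigoplus_{u\mid\infty}H_1(A'(\bar K_u),\mathbf Q)^{D_u},$$
after tensoring with $E$ over $\mathbf Q$. These $\operatorname{End}(A')\otimes\mathbf Q$-modules become isomorphic over $\mathbf R$, so they are isomorphic. Hence the sum is zero.
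* Let $\Pi$ be the image of $G_K$ in $\operatorname{GL}(V_\ell A)$. The image of $G_K$ in $\Pi\times G$ has index at most $|G|$. Since $\Pi$ is topologically finitely generated, there are finitely many such subgroups. So $\nu(V)$ is bounded independently of $\phi_0$.

Cut each $\mathcal P_j$ into pieces on which $\log Np$ ranges over an interval of length $1/n$. A *box* is a product of one piece from each $\mathcal P_j$, with the primes of $S$ removed. Fix $e\in(\mathbf F_\ell^\times)^n$ and put $\chi_{x,e}=\prod\psi_{x_j}^{e_j}$. By the Chebotarev theorem for the fixed field defining $\mathcal P$, every box satisfies (F3).

Theorem 1.4 now shows that, for large $B$, at most a proportion $\varepsilon_n$ of the points $x$ of any box have $\phi_0\chi_{x,e}\in\mathcal B$. Here $\varepsilon_n$ is independent of $\phi_0$, and $\varepsilon_n\to0$ as $n\to\infty$.

**Summing over extensions.** Write $Nx=\prod Nx_j$. If $\phi_0\chi_{x,e}$ is typical, then so is $\phi_0$. Since $(1-1/n)^{-n}\le4$, Lemmas 5.2 and 5.3 give
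$$\sum_{\phi\in\mathcal B}w(H(\phi))\le o(\mathcal N)+\frac4{\prod\Lambda_j}\sum_{\phi_0\text{ typical}}\ \sum_{\substack{x,e\\ \phi_0\chi_{x,e}\in\mathcal B}}w(H(\phi_0)Nx),$$
where $x$ runs over the boxes.

On a box, $Nx$ varies by a factor less than $3$. So the largest weight on a box is at most $w(H(\phi_0)Nx/3)$ for every $x$ in it. By the bound for boxes and (11), the double sum is at most
$$\varepsilon_n\sum_{x,e}\sum_{\phi_0}w(H(\phi_0)Nx/3)\le(3+o(1))\,\varepsilon_n\,\mathcal N\prod\Lambda_j.$$
Thus $\mathcal B$ has weight at most $(12\varepsilon_n+o(1))\mathcal N$. Since $n$ is arbitrary, its weight is $o(\mathcal N)$.

**From ranks to points.** By Lemma 5.3, almost every $\phi$ lies outside $\mathcal B$ and has a large prime of good reduction with inertia group $C$. Take such a $\phi$, and let $P\in A(L)$ and $\sigma\in C$.

The point $\sigma P-P$ has trace zero under $C$. Since $C$ acts trivially on $A(L)\otimes\mathbf Q$, it is torsion. It also reduces to zero above the chosen prime, because $\sigma$ lies in inertia. The kernel of reduction is torsion-free, since the ramification index is bounded and the residue characteristic is large. So $\sigma P=P$. The group $\Omega$ is generated by finitely many subgroups $C$, and Theorem 1.2 follows.

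For Corollary 1.3, let $A$ be the Jacobian of the curve and let $P$ be an $L$-point of the curve. The same argument shows that the divisor class of $\sigma P-P$ is zero. Since the genus is positive, $\sigma P=P$. ∎
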